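\documentclass{article}

\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\fg}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\drm}{\mathrm d}
\newcommand{\euler}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Form bounded curvature and the spectral gap on loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
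\maketitle

\begin{abstract}
We consider the pinned Wiener measure on the based loop group of a compact, simply connected Lie group. We prove that its Ornstein-Uhlenbeck operator has a spectral gap and that the logarithmic Sobolev inequality is false. We also find the optimal substitute for the latter, in which $\log F^2$ is replaced by $\sqrt{\log F^2}\,\log\log F^2$. The main step is a quadratic form bound for the negative curvature. As far as we know, both questions had been open since the work of Getzler and Gross around 1990.
\end{abstract}

\section{Introduction}

Brownian motion on a compact Lie group $G$ satisfies the same Poincar\'e and logarithmic Sobolev inequalities as flat Wiener space. The situation changes when the path is conditioned to return to its starting point. Let $\mu$ be the resulting measure on loops and $\cE$ its natural Dirichlet form. The Bakry-\'Emery curvature of this space is unbounded from below, see Getzler \cite{Ge}. Gross \cite{Gr91} proved a logarithmic Sobolev inequality with an additional unbounded potential, and he showed in \cite{Gr93} that $\cE$ is irreducible if $G$ is simply connected. This left two questions. Can the potential be removed? And does at least the Poincar\'e inequality
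\begin{equation}\label{poincare}
\lambda\Var_\mu(F)\leq\cE(F)
\end{equation}
hold with some $\lambda>0$?

Positive answers are known after a change of the measure. Driver and Lohrenz \cite{DL} proved a logarithmic Sobolev inequality for the heat kernel measure on the loop group, and Gong, R\"ockner and Wu \cite{GRW} obtained a spectral gap for loop space measures weighted with a ground state. For the pinned Wiener measure itself, Aida \cite{Ai} proved a weak form of the spectral gap on simply connected compact manifolds. Chen, Li and Wu \cite{CLW} proved \eqref{poincare} for loops in hyperbolic space, while Eberle \cite{Eb} found simply connected compact manifolds for which it fails. We are not aware of an earlier answer to either question for any non-trivial simply connected compact group.

Our approach comes from the work of M\"unch and Rose \cite{MR} on graphs. They obtain a spectral gap in the presence of negative curvature by replacing the pointwise curvature bound with the form inequality $\frac12L+\rho\geq K$, so that the Laplacian $L$ pays for the negative part of the curvature $\rho$. On loop groups, the negative curvature is of the size of a $\fg$-valued random variable $\xi$, the mean angular velocity of the loop. We show that the Dirichlet form pays for it with a logarithm to spare:
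\begin{equation}\label{formbound}
\int|\xi|\log(\euler+|\xi|)\,F^2\,\drm\mu\leq C\Big(\cE(F)+\int F^2\,\drm\mu\Big).
\end{equation}
The reason is that there are about $|\xi|$ negatively curved directions, the $j$-th having curvature of order $-|\xi|/j$. Each direction satisfies a form inequality of its own, and these inequalities can be added. This agrees with Witten's picture \cite{Wi}, in which the local ground state energy at a saddle is given by the sum of the negative Hessian eigenvalues.

We prove \eqref{formbound} in Theorem~\ref{thm:form}. Together with Gross' inequality, it yields a potential-free inequality of logarithmic Sobolev type, Theorem~\ref{thm:entropy}. From this we deduce the Poincar\'e inequality for every simply connected compact group, Theorem~\ref{thm:gap}. Finally, test functions concentrated near long closed geodesics show that Theorem~\ref{thm:entropy} is optimal, so the answer to the first question is negative, see Theorem~\ref{thm:sharp} and Corollary~\ref{cor:noLSI}. Our proof gives no explicit value for $\lambda$. We work with the invariant gradient of \cite{Gr91} and do not treat the Levi-Civita gradient on loop spaces of manifolds.

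\section{The setup}

\subsection{Pinned Wiener measure and its Dirichlet form}

Throughout, $G\neq\{\one\}$ is a compact, connected and simply connected Lie group, written as a matrix group. Its Lie algebra $\fg$ satisfies $[\fg,\fg]=\fg$. We fix an $\Ad$-invariant inner product $\langle\cdot,\cdot\rangle$ on $\fg$. Since it can be rescaled, there is no loss in taking loops of duration one. We write $A\lesssim B$ if $A\leq CB$ with $C$ depending only on $G$ and the inner product. The inner product and norm of $L^2([0,1],\fg)$ are $(\cdot,\cdot)$ and $\|\cdot\|$.

Let $\bP$ be the law of Brownian motion $\gamma\colon[0,1]\to G$ with $\gamma(0)=\one$, and let $(\cF_s)$ be its filtration. The heat kernel $p_t$ with respect to normalized Haar measure is smooth, positive and invariant under conjugation and inversion. The bridge $\mu_g$ from $\one$ to $g\in G$ has density $p_{1-s}(\gamma(s)^{-1}g)/p_1(g)$ with respect to $\bP$ on $\cF_s$, $s<1$. We put $\mu:=\mu_\one$ and denote the norm of $L^p(\mu)$ by $\|\cdot\|_p$. As usual, $\Ent_\mu(F^2):=\int F^2\log(F^2/\|F\|_2^2)\,\drm\mu$.

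Let $H$ be the Hilbert space of absolutely continuous $h\colon[0,1]\to\fg$ with $h(0)=0$ and finite norm $\|h'\|$, and let $H_0:=\{h\in H\mid h(1)=0\}$. An orthonormal basis of $H_0$ is
\begin{equation}\label{basis}
u_\alpha(s):=\frac{\sqrt2\sin(\pi js)}{\pi j}\,a,\qquad\alpha=(j,a),
\end{equation}
where $j\geq1$ and $a$ runs through an orthonormal basis of $\fg$.

\begin{definition}
A \emph{cylinder function} is a smooth function of finitely many values $\gamma(s_1),\dots,\gamma(s_n)$. For such $F$ and $h\in H$, we set
\[
\partial_hF(\gamma):=\frac{\drm}{\drm\eps}\Big|_{\eps=0}F(\gamma\euler^{\eps h}).
\]
The gradients $\nabla F\in H_0$ and $\widetilde\nabla F\in H$ represent $h\mapsto\partial_hF$ on $H_0$ and on $H$, respectively. We define
\[
\cE(F):=\int|\nabla F|^2\,\drm\mu,\qquad\cE_1(F):=\cE(F)+\|F\|_2^2.
\]
\end{definition}

The form $\cE$ is closable by \eqref{ibp} below. Its closure is a conservative Dirichlet form with domain $D(\cE)$, on which the chain and product rules hold. Its generator is the Ornstein-Uhlenbeck operator $L\geq0$. The map $\gamma\mapsto\gamma^{-1}$ preserves $\bP$ and $\mu$, so multiplying from the left instead gives an equivalent problem.

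Under $\bP$, the Stratonovich integral $b(s):=\int_0^s\gamma^{-1}\circ\drm\gamma$ is a standard Brownian motion in $\fg$. For $\psi\in L^2([0,1],\fg)$, let
\[
B(\psi):=\int_0^1\langle\psi,\drm b\rangle.
\]
These variables also make sense under $\mu_g$. Indeed, on $\cF_{1/2}$ the density of $\mu_g$ is bounded uniformly in $g$, and the reversed path $s\mapsto g^{-1}\gamma(1-s)$ has law $\mu_{g^{-1}}$. We define the increments of $b$ on $[\frac12,1]$ as minus those of the reversed path. In this way, moment bounds and $L^2$-limits on either half of the interval pass from $\bP$ to $\mu_g$. We will use the quantities
\[
\xi:=b(1),\qquad Q:=\int_0^1|b(s)-s\xi|^2\,\drm s=\sum_\alpha\frac{B(u_\alpha')^2}{\pi^2j^2}.
\]

The next lemma is standard, compare \cite{MM,Gr91}. We include the argument to fix the conventions.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item We have $\int\euler^{B(\psi)}\drm\mu_g\lesssim\euler^{\|\psi\|^2}$. In particular, $\int B(\psi)^2\drm\mu_g\lesssim\|\psi\|^2$.
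\item Let $k$ be a path in $G$ of finite energy with $k(0)=\one$, and put $Z_k:=\exp\big(B(k^{-1}k')-\frac12\|k^{-1}k'\|^2\big)$. For measurable $F\geq0$,
\begin{equation}\label{cm}
p_1(\one)\int F(\gamma k)\,\drm\mu=p_1(k(1))\int FZ_k\,\drm\mu_{k(1)}.
\end{equation}
If $k$ is smooth, then almost surely
\begin{equation}\label{gauge}
B(\psi)(\gamma k)=B(\Ad_k\psi)(\gamma)+(\psi,k^{-1}k').
\end{equation}
\item For smooth $\psi$, we have $B(\psi)\in D(\cE)$ and
\begin{equation}\label{gradB}
\partial_hB(\psi)=(\psi,h')+B([h,\psi])=\int_0^1\Big\langle h'(r),\psi(r)+\int_r^1[\psi,\drm b]\Big\rangle\,\drm r.
\end{equation}
The same holds with $\bP$ and $\widetilde\nabla$ in place of $\mu$ and $\nabla$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), split the interval in halves and apply the Cauchy-Schwarz inequality.

Under $\bP$, formula \eqref{gauge} is It\^o's product rule, and Girsanov's theorem shows that the law of $\gamma k$ is $Z_k\bP$. Suppose that $k$ is constant on $[s,1]$ and that $F$ is $\cF_s$-measurable, where $s<1$. Conjugation invariance gives
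\[
p_{1-s}(\gamma(s)^{-1})=p_{1-s}\big((\gamma k)(s)^{-1}k(1)\big),
\]
and \eqref{cm} follows. Letting $s\to1$ removes the condition on $F$. A general $k$ is approximated in energy by paths with the same endpoint which are constant near $1$, and the densities converge in $L^1(\mu_{k(1)})$ by (i). Under $\mu$, formula \eqref{gauge} holds for $\psi$ vanishing near $1$ by absolute continuity, and then for all $\psi$ by (i) and \eqref{cm}.

For (iii), let $\ell\colon G\to\fg$ be $\exp^{-1}$ multiplied by a smooth radial cutoff which equals one near $\one$. For even $n$, put $s_i:=i/n$, $z_i:=\gamma(s_{i-1})^{-1}\gamma(s_i)$ and
\[
B_n:=\sum_{i=1}^n\langle\psi(s_i),\ell(z_i)\rangle.
\]
Under $\bP$, the variables $\ell(z_i)-(b(s_i)-b(s_{i-1}))$ are independent and centered with variance $O(n^{-2})$. So Riemann sums of this type converge in $L^2(\bP)$ to the corresponding Wiener integrals. Since $\ell(z^{-1})=-\ell(z)$, they also converge in $L^2(\mu)$. Let $M(z)a:=\frac{\drm}{\drm\eps}|_{\eps=0}\,\ell(z\euler^{\eps a})$. Then $M$ is bounded and continuous, and $M(\one)$ is the identity. As $\ell$ is equivariant under conjugation,
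\[
\partial_hB_n=\sum_i\big\langle\psi(s_i),M(z_i)(h(s_i)-h(s_{i-1}))\big\rangle+\sum_i\big\langle h(s_{i-1}),[\psi(s_i),\ell(z_i)]\big\rangle.
\]
Hence, for $r\in(s_{i-1},s_i)$,
\[
(\widetilde\nabla B_n)'(r)=M(z_i)^*\psi(s_i)+\sum_{l>i}[\psi(s_l),\ell(z_l)].
\]
This converges to $\psi(r)+\int_r^1[\psi,\drm b]$ in $L^2(\drm r\otimes\bP)$ and in $L^2(\drm r\otimes\mu)$.
\end{proof}

Differentiating \eqref{cm} along $k=\euler^{\eps h}$ gives the integration by parts formula
\begin{equation}\label{ibp}
\int\partial_hF\,\drm\mu=\int F\,B(h')\,\drm\mu,\qquad h\in H_0,\ F\in D(\cE).
\end{equation}
Taking constant $\psi$ in \eqref{gradB}, we find
\begin{equation}\label{gradxi}
|\nabla\xi|^2\leq|\widetilde\nabla\xi|^2\lesssim V:=1+|\xi|^2+Q.
\end{equation}

\subsection{Variable curvature and form bounds}

Formally, $\mu$ is the Gibbs measure of the energy of a loop, and by \eqref{ibp} the derivative of the energy in direction $h$ is $B(h')$. The second derivative is the unbounded part of the Bakry-\'Emery curvature. This motivates the following terminology, although no geometric interpretation is used in the proofs.

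\begin{definition}
For smooth $h\in H_0$ with $\|h'\|=1$, the \emph{curvature in direction $h$} is
\[
\rho_h:=\partial_hB(h')=1+B([h,h']).
\]
A measurable function $W\geq0$ is called \emph{form bounded} if $\int WF^2\,\drm\mu\lesssim\cE_1(F)$ for all $F\in D(\cE)$.
\end{definition}

Two kinds of directions will be needed. If $h$ takes values in a fixed line of $\fg$, then $\rho_h=1$ as in flat space. To see negative curvature, let $a,a'\in\fg$ be orthonormal, $\eta:=[a,a']$, and
\begin{equation}\label{helix}
h_j(s):=\frac{(\cos(2\pi js)-1)\,a-\sin(2\pi js)\,a'}{2\pi j},\qquad j\geq1.
\end{equation}
These functions are orthonormal in $H_0$, and $[h_j,h_j'](s)=-(1-\cos(2\pi js))\,\eta/(2\pi j)$. Therefore,
\begin{equation}\label{curv}
\rho_{h_j}=1-\frac{\langle\eta,\xi\rangle}{2\pi j}+\frac{B(\cos(2\pi j\,\cdot)\,\eta)}{2\pi j}.
\end{equation}

In each single direction, the curvature is non-negative in the spectral sense.

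\begin{lemma}\label{lem:direction}
Let $h\in H_0$ be smooth with $\|h'\|=1$, and let $F\in D(\cE)$ be bounded. Then
\[
2\int(\partial_hF)^2\,\drm\mu+\int\rho_hF^2\,\drm\mu\geq\frac12\int B(h')^2F^2\,\drm\mu.
\]
\end{lemma}

\begin{proof}
A bounded element of $D(\cE)$ is the limit, in $\cE_1$ and almost everywhere, of uniformly bounded cylinder functions. So we may assume that $F$ is a cylinder function. Write $\delta:=B(h')$. By \eqref{ibp} applied to $F^2\delta$,
\[
\int\partial_h(F^2)\,\delta\,\drm\mu=\int F^2(\delta^2-\rho_h)\,\drm\mu.
\]
Consequently,
\[
0\leq2\int\Big(\partial_hF-\frac\delta2F\Big)^2\drm\mu=2\int(\partial_hF)^2\,\drm\mu+\int\Big(\rho_h-\frac{\delta^2}2\Big)F^2\,\drm\mu.\qedhere
\]
\end{proof}

\section{Form bounds for the negative curvature}

We now apply Lemma~\ref{lem:direction} to both kinds of directions. The flat ones control all Fourier modes of $\drm b$ except for the constant mode $\xi$. The curved ones control the mean value of $\xi$.

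\begin{lemma}\label{lem:modes}
Let $F\in D(\cE)$ be bounded.
\begin{enumerate}[(i)]
\item If $a\in\fg$ and $\varphi$ is a smooth real function on $[0,1]$ with mean zero, then
\[
\int B(\varphi a)^2F^2\,\drm\mu\leq4\|\varphi a\|^2\cE_1(F).
\]
In particular, $\int QF^2\,\drm\mu\lesssim\cE_1(F)$.
\item For every integer $J\geq1$,
\[
\log(1+J)\,\Big|\int\xi F^2\,\drm\mu\Big|\lesssim\cE(F)+J\|F\|_2^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), normalize $\|\varphi a\|=1$ and use Lemma~\ref{lem:direction} with $h'=\varphi a$, for which $\rho_h=1$. The bound for $Q$ follows from its series expansion.

For (ii), we add Lemma~\ref{lem:direction} over the orthonormal directions $h_1,\dots,h_J$ from \eqref{helix}. With $\sigma_J:=\sum_{j\leq J}1/j$ and $\varphi_J(s):=\sum_{j\leq J}\cos(2\pi js)/j$, formula \eqref{curv} gives
\[
\frac{\sigma_J}{2\pi}\int\langle\eta,\xi\rangle F^2\,\drm\mu\leq2\cE(F)+J\|F\|_2^2+\frac1{2\pi}\int B(\varphi_J\eta)F^2\,\drm\mu.
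\]
The functions $\varphi_J$ have mean zero and are bounded in $L^2$ uniformly in $J$. By (i) and $|t|\leq1+t^2$, the last term is $\lesssim\cE_1(F)$. Exchanging $a$ and $a'$ gives the same estimate for $-\eta$. The brackets of the elements of an orthonormal basis span $\fg$, and $\sigma_J\geq\log(1+J)$, which proves (ii).
\end{proof}

To move the absolute value inside the integral, we localize in $\xi$. A Whitney covering of $\fg$ provides a locally finite family of smooth functions $\chi_0,\chi_1,\dots$ with
\[
\sum_i\chi_i^2=1,\qquad\sum_i|\drm\chi_i(x)|^2\lesssim\frac1{1+|x|^2}.
\]
Here $\chi_0$ is supported in $\{|x|\leq2\}$, and for $i\geq1$ the function $\chi_i$ is supported in a ball with center $x_i$ and radius $r_i/2$, where $r_i:=|x_i|\geq1$. We set $r_0:=1$ and
\[
\Phi(r):=r\log(\euler+r),\qquad r\geq0.
\]

\begin{theorem}\label{thm:form}
The function $\Phi(|\xi|)$ is form bounded. More precisely, if $F\in D(\cE)$ is bounded and $F_i:=\chi_i(\xi)F$, then
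\begin{equation}\label{localized}
\sum_i\Phi(r_i)\|F_i\|_2^2\lesssim\sum_i\cE_1(F_i)\lesssim\cE_1(F).
\end{equation}
\end{theorem}

\begin{proof}
The functions $F_i$ are bounded and lie in $D(\cE)$ by Lemma~\ref{lem:basic}. Since $\sum_i\chi_i\,\drm\chi_i=0$, we have
\[
\sum_i|\nabla F_i|^2=|\nabla F|^2+F^2\sum_i|\nabla(\chi_i(\xi))|^2.
\]
By \eqref{gradxi}, the last sum is $\lesssim V/(1+|\xi|^2)\leq1+Q$. So the second inequality in \eqref{localized} follows from Lemma~\ref{lem:modes}(i).

Let $i\geq1$. Wherever $F_i\neq0$, we have $\langle x_i/r_i,\xi\rangle\geq r_i/2$. Lemma~\ref{lem:modes}(ii) with $J=\lceil r_i\rceil$ yields
\[
r_i\log(1+r_i)\|F_i\|_2^2\leq C\big(\cE(F_i)+r_i\|F_i\|_2^2\big).
\]
If $\log(1+r_i)\geq2C$, the last term is absorbed on the left. Otherwise, and also for $i=0$, we have $\Phi(r_i)\lesssim1$. In all cases $\Phi(r_i)\|F_i\|_2^2\lesssim\cE_1(F_i)$, which is the first inequality.

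Finally, $|\xi|\leq2r_i$ wherever $F_i\neq0$. Hence $\int\Phi(|\xi|)F^2\,\drm\mu\lesssim\cE_1(F)$, and this extends to unbounded $F$ by truncation.
\end{proof}

\section{Entropy estimates and form bounded curvature}

On the path group, we have
\begin{equation}\label{pathLSI}
\Ent_\bP(F^2)\leq2\int|\widetilde\nabla F|^2\,\drm\bP
\end{equation}
for cylinder functions and their limits, see \cite{Gr91}. This is the Gaussian logarithmic Sobolev inequality \cite{Gr75}, since $|\widetilde\nabla F|$ is the norm of the Malliavin derivative of $F$ with respect to the Brownian motion $\int\circ\,\drm\gamma\,\gamma^{-1}$. The following proposition and the method of its proof are due to Gross \cite{Gr91}. We derive it in the form we need.

\begin{proposition}\label{prop:gross}
For bounded $F\in D(\cE)$,
\[
\Ent_\mu(F^2)\lesssim\cE_1(F)+\int|\xi|^2F^2\,\drm\mu.
\]
\end{proposition}

\begin{proof}
We may assume that $F$ is a cylinder function with $\|F\|_2=1$. Let $U\subset\fg$ be a small ball around $0$ on which $\exp$ is a chart, and let $\omega$ be Haar measure in this chart. For a path with $\gamma(1)=\euler^x$, $x\in U$, put
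\[
k_x(s):=\euler^{sx},\qquad\hat\gamma:=\gamma k_x^{-1},\qquad Z:=Z_{k_x}(\gamma)=\exp\Big(\langle x,\xi\rangle-\frac12|x|^2\Big).
\]
Then $\hat\gamma$ is a loop. Since $\bP=\int\mu_g\,p_1(g)\,\drm g$, formula \eqref{cm} shows that
\begin{equation}\label{product}
\int\vartheta(x)\,A(\hat\gamma)\,Z\,\drm\bP=p_1(\one)\int\vartheta\,\drm\omega\int A\,\drm\mu
\end{equation}
for all bounded $\vartheta$ supported in $U$ and all $A\in L^1(\mu)$. By \eqref{gauge} and integration by parts in time,
\[
b(\gamma)(s)=\Ad_{k_x(s)^{-1}}b(\hat\gamma)(s)-\int_0^s(\Ad_{k_x^{-1}})'\,b(\hat\gamma)\,\drm r+sx.
\]
As $V$ is comparable to $1+|b(1)|^2+\|b\|^2$, we get $V(\gamma)\lesssim V(\hat\gamma)$.

Fix $\theta\in C_c^\infty(U)$ with $p_1(\one)\int\theta^2\,\drm\omega=1$ and define
\[
\widetilde F(\gamma):=\theta(x)\,Z^{1/2}F(\hat\gamma),
\]
extended by zero. This is a smooth function of $\xi$ and finitely many values of $\gamma$, with at most exponential growth in $\xi$. By Lemma~\ref{lem:basic}(iii) and truncation, it is admissible in \eqref{pathLSI}. By \eqref{product}, we have $\int\widetilde F^2\,\drm\bP=1$. Since $\theta^2\log\theta^2$ is bounded and $|\log Z|\lesssim V$, the same formula gives
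\[
\Ent_\bP(\widetilde F^2)\geq\Ent_\mu(F^2)-C\int VF^2\,\drm\mu.
\]

It remains to estimate the gradient. Let $h\in H$, define $x_\eps$ by $\euler^{x_\eps}=\euler^x\euler^{\eps h(1)}$, and put $\dot k:=\frac{\drm}{\drm\eps}|_{\eps=0}\,k_{x_\eps}$. The derivative of $F(\hat\gamma)$ in direction $h$ is $(\partial_{\hat h}F)(\hat\gamma)$, where
\[
\hat h:=\Ad_{k_x}h-\dot k\,k_x^{-1}.
\]
We have $\hat h\in H_0$ and $\|\hat h'\|\lesssim\|h'\|$. Moreover, $|\widetilde\nabla\log Z|^2\lesssim V$ by \eqref{gradxi}. Thus,
\[
|\widetilde\nabla\widetilde F|^2\lesssim(\theta^2+|\drm\theta|^2)(x)\;Z\;\big(|\nabla F|^2+VF^2\big)(\hat\gamma).
\]
Now \eqref{pathLSI} and \eqref{product} imply $\Ent_\mu(F^2)\lesssim\cE(F)+\int VF^2\,\drm\mu$. The contribution of $Q$ to $V$ is controlled by Lemma~\ref{lem:modes}(i).
\end{proof}

The potential $|\xi|^2$ grows too fast for Theorem~\ref{thm:form}. We therefore use only a fraction $\Phi(r_i)/r_i^2$ of the entropy on the $i$-th piece. For the general principle of combining local inequalities with a bound at infinity, see \cite{CGWW}. We write $\log_+:=\max\{\log,0\}$.

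\begin{theorem}\label{thm:entropy}
For all $F\in D(\cE)$ with $\|F\|_2=1$,
\[
\int F^2\,\Phi\Big(\sqrt{\log_+F^2}\Big)\,\drm\mu\lesssim\cE_1(F).
\]
\end{theorem}

\begin{proof}
By Fatou's lemma, it suffices to consider bounded $F$. Let $f:=\log_+F^2$, so that $\int\euler^f\drm\mu\leq2$. The variational formula for the entropy and Proposition~\ref{prop:gross} give
\[
\int fF_i^2\,\drm\mu\leq\Ent_\mu(F_i^2)+\|F_i\|_2^2\log2\lesssim\cE_1(F_i)+r_i^2\|F_i\|_2^2.
\]
Since $\Phi$ is increasing and $\Phi(t)/t^2$ is decreasing, we have $\Phi(t)\leq\Phi(r)(1+t^2/r^2)$ for $t\geq0$ and $r\geq1$. Also $\Phi(r_i)/r_i^2\leq\Phi(1)$. Hence,
\begin{align*}
\int F^2\,\Phi(\sqrt f)\,\drm\mu&\leq\sum_i\Phi(r_i)\Big(\|F_i\|_2^2+\frac1{r_i^2}\int fF_i^2\,\drm\mu\Big)\\
&\lesssim\sum_i\big(\Phi(r_i)\|F_i\|_2^2+\cE_1(F_i)\big),
\end{align*}
and \eqref{localized} bounds the right hand side by $C\cE_1(F)$.
\end{proof}

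\section{Spectral gap and simple connectedness}

So far, all estimates contain the term $\|F\|_2^2$ on the right. To remove it, we rely on two published results.
\begin{enumerate}[(A)]
\item (Gross \cite{Gr93}.) Let $G$ be compact and simply connected. If a measurable function satisfies $F(\gamma k)=F(\gamma)$ $\mu$-almost everywhere for each based loop $k$ of finite energy, then it is constant $\mu$-almost everywhere.
\item (Wang \cite{Wa}, extending Miclo \cite{Mi}.) Let $\cE$ be a symmetric conservative Dirichlet form on a probability space such that $\cE(F)=0$ only for constant $F$. If there are $C_1,C_2$ with $\|F\|_2^2\leq C_1\cE(F)+C_2\|F\|_1^2$ for all $F\in D(\cE)$, then the Poincar\'e inequality holds.
\end{enumerate}

\begin{theorem}\label{thm:gap}
Let $G$ be a compact, connected and simply connected Lie group with an $\Ad$-invariant inner product. Then there is $\lambda>0$ such that
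\[
\lambda\Var_\mu(F)\leq\cE(F),\qquad F\in D(\cE).
\]
Equivalently, $\|\euler^{-tL}F-\int F\,\drm\mu\|_2\leq\euler^{-\lambda t}\|F\|_2$ for all $F\in L^2(\mu)$ and $t\geq0$.
\end{theorem}

\begin{proof}
We verify the assumptions of (B). For $h\in H_0$ and a cylinder function $F$, Lemma~\ref{lem:basic} gives
\[
\int|F(\gamma\euler^h)-F(\gamma)|\,\drm\mu\leq\int_0^1\int|\partial_hF|\,Z_{\euler^{th}}\,\drm\mu\,\drm t\leq C(h)\,\cE(F)^{1/2}.
\]
Since $Z_{\euler^h}\in L^2(\mu)$, this extends to $D(\cE)$. So $\cE(F)=0$ implies that $F$ is invariant under every $\euler^h$. The group of based loops of finite energy is connected because $\pi_1(G)$ is trivial, and hence it is generated by these elements. By (A), $F$ is constant.

Next, let $\|F\|_2=1$ and $M>1$. By Theorem~\ref{thm:entropy},
\[
1\leq M\|F\|_1+\int_{\{|F|>M\}}F^2\,\drm\mu\leq M^2\|F\|_1^2+\frac14+\frac{C\,(\cE(F)+1)}{\Phi(\sqrt{2\log M})}.
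\]
Fix $M$ with $\Phi(\sqrt{2\log M})\geq4C$. By homogeneity, we obtain
\[
\|F\|_2^2\leq\frac12\cE(F)+2M^2\|F\|_1^2,\qquad F\in D(\cE),
\]
and (B) applies.
\end{proof}

\begin{remark}
Simple connectedness cannot be dropped. Otherwise, the indicator function of a homotopy class of loops is non-constant and has zero energy.
\end{remark}

\section{Closed geodesics and the logarithmic Sobolev inequality}

A neighborhood of a closed geodesic of length $n$ has measure about $\euler^{-cn^2}$. A logarithmic Sobolev inequality would force every normalized function concentrated there to have energy of order at least $n^2$. We construct one with energy of order $n\log n$. It is obtained by translating $\mu$ to the geodesic and then randomizing the first $n$ modes, with variances suggested by \eqref{curv}.

\begin{proposition}\label{prop:test}
There is $c>0$ such that for all large integers $n$ there exists a probability density $f$ with respect to $\mu$ with $\sqrt f\in D(\cE)$ and
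\[
\cE(\sqrt f)\lesssim n\log n,\qquad\int_{\{\log f\geq c^2n^2\}}f\,\drm\mu\geq\frac12.
\]
\end{proposition}

\begin{proof}
Choose $X\in\fg\setminus\{0\}$ with $\euler^X=\one$. For the indices $\alpha=(j,a)$ in \eqref{basis} with $j\leq n$, let $z_\alpha$ be independent with density $\cos^2(\pi z/2)$ on $[-1,1]$, and put $y_\alpha:=\sqrt{j/n}\,z_\alpha$. We write $\bE$ for the expectation over these variables. Define
\[
h:=\sum_{j\leq n}y_\alpha u_\alpha,\qquad k(s):=\euler^{nsX}\euler^{h(s)},\qquad v:=k^{-1}k',\qquad f:=\bE Z_k.
\]
Each $k$ is a smooth based loop, so $f$ is a positive probability density by \eqref{cm}. By Lemma~\ref{lem:basic}, the variables $Z_k$ belong to $D(\cE)$ and depend continuously on the parameter $y$, which ranges over a compact set. Hence $f\in D(\cE)$ and $\nabla f=\bE\nabla Z_k$.

We begin with some bounds on $v$. Since $|u_\alpha|\lesssim1/j$ and $|u_\alpha'|\lesssim1$, we have, uniformly in $s$,
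\begin{equation}\label{hmoments}
\bE|h(s)|^2\lesssim\frac{\log n}n,\qquad\bE|h'(s)|^2\lesssim n.
\end{equation}
From $v=n\Ad_{\euler^{-h}}X+\int_0^1\Ad_{\euler^{-th}}h'\,\drm t$, we get
\begin{equation}\label{vbounds}
|v|\lesssim n+|h'|,\qquad|v-nX|\lesssim n|h|+|h'|,\qquad\bE\|v-nX\|^2\lesssim n\log n.
\end{equation}
Put $\bar B(\psi):=B(\psi)-(\psi,v)$. By \eqref{cm}, \eqref{gauge} and Lemma~\ref{lem:basic}(i),
\begin{equation}\label{centered}
\int\bar B(\psi)^2Z_k\,\drm\mu=\int B(\Ad_k\psi)^2\,\drm\mu\lesssim\|\psi\|^2.
\end{equation}

We now compute the gradient of $f$. By \eqref{gradB} and $\langle[u_\alpha,v],v\rangle=0$,
\[
\partial_{u_\alpha}Z_k=Z_k\big((v,u_\alpha')-\bar B([v,u_\alpha])\big).
\]
For $j\leq n$, let
\[
w_\alpha:=k^{-1}\frac{\partial k}{\partial y_\alpha}=\int_0^1\Ad_{\euler^{-th}}u_\alpha\,\drm t,\qquad\tau_\alpha:=\pi\sqrt{n/j}\,\tan(\pi z_\alpha/2).
\]
Then $\partial v/\partial y_\alpha=w_\alpha'+[v,w_\alpha]$, so that $\partial Z_k/\partial y_\alpha=Z_k\bar B(w_\alpha'+[v,w_\alpha])$. Integration by parts in $y_\alpha$ gives
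\[
\bE\big[Z_k\bar B(w_\alpha'+[v,w_\alpha])\big]=\bE[Z_k\tau_\alpha].
\]
For $j>n$, set $w_\alpha:=0$ and $\tau_\alpha:=0$. For every $\alpha$, we conclude that
\[
\partial_{u_\alpha}f=\bE\Big[Z_k\big((v,u_\alpha')+\bar B(\psi_\alpha)-\tau_\alpha\big)\Big],\qquad\psi_\alpha:=w_\alpha'+[v,w_\alpha-u_\alpha].
\]
The Cauchy-Schwarz inequality and \eqref{centered} yield
\begin{equation}\label{fisher}
\int\frac{|\nabla f|^2}f\,\drm\mu\lesssim\sum_\alpha\bE\big[(v,u_\alpha')^2+\tau_\alpha^2+\|\psi_\alpha\|^2\big].
\end{equation}

We bound the three sums. The $u_\alpha'$ are orthonormal and have mean zero, so $\sum_\alpha(v,u_\alpha')^2\leq\|v-nX\|^2$, and \eqref{vbounds} applies. For $j\leq n$, we have $\bE\tau_\alpha^2=\pi^2n/j$. Moreover,
\[
|w_\alpha-u_\alpha|\lesssim\frac{\min\{|h|,1\}}j,\qquad|w_\alpha'|\lesssim1+\frac{|h'|}j,
\]
and so $|\psi_\alpha|\lesssim1+(n|h|+|h'|)/j$. By \eqref{hmoments}, this gives $\bE\|\psi_\alpha\|^2\lesssim1+j^{-2}n\log n$. For $j>n$, we have $\bE\|\psi_\alpha\|^2\lesssim j^{-2}\bE\|v\|^2\lesssim n^2/j^2$. Altogether, \eqref{fisher} is $\lesssim n\log n$. Applying the chain rule to $\sqrt{f+\eps}$ and letting $\eps\to0$, we obtain $\sqrt f\in D(\cE)$ and the energy bound.

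For the second claim, let $\nu:=f\mu$ and $S:=\{B(X)\geq n|X|^2/2\}$. We have
\[
B(X)=n|X|^2+(X,v-nX)+\bar B(X).
\]
By \eqref{vbounds}, \eqref{centered} and Chebyshev's inequality, $\nu(S^c)\lesssim(\log n)/n$. On the other hand, Lemma~\ref{lem:basic}(i) with $\psi=nX/4$ gives $\mu(S)\lesssim\euler^{-n^2|X|^2/16}$. With $c^2:=|X|^2/32$, it follows that
\[
\nu(\log f<c^2n^2)\leq\nu(S^c)+\euler^{c^2n^2}\mu(S)\to0,\qquad n\to\infty.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:sharp}
Let $\Psi\colon[0,\infty)\to[0,\infty)$ be continuous and non-decreasing. The following are equivalent.
\begin{enumerate}[(i)]
\item There is $C$ such that all cylinder functions with $\|F\|_2=1$ satisfy
\[
\int F^2\,\Psi\Big(\sqrt{\log_+F^2}\Big)\,\drm\mu\leq C\,\cE_1(F).
\]
\item $\Psi(r)=O(r\log r)$ as $r\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (ii) holds, then $\Psi\leq C(1+\Phi)$, and (i) follows from Theorem~\ref{thm:entropy}. Conversely, (i) extends to $D(\cE)$ by Fatou's lemma. Inserting $F=\sqrt f$ from Proposition~\ref{prop:test} shows $\Psi(cn)=O(n\log n)$, and (ii) follows by monotonicity.
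\end{proof}

In particular, the potential in Gross' inequality cannot be replaced by a constant.

\begin{corollary}\label{cor:noLSI}
There is no constant $C$ such that $\Ent_\mu(F^2)\leq C\,\cE_1(F)$ for all cylinder functions $F$.
\end{corollary}

\begin{proof}
For $\|F\|_2=1$, we have $\int F^2\log_+F^2\,\drm\mu\leq\Ent_\mu(F^2)+1/\euler$. Such a constant would therefore give Theorem~\ref{thm:sharp}(i) with $\Psi(r)=r^2$.
\end{proof}

\end{document}
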